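# Reflection equation and Drinfeld presentations of twisted Yangians of all types

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a universal K-matrix for the Yangian of any complex simple Lie algebra with any involution. It gives a reflection equation presentation of the twisted Yangian of every symmetric pair, on every nontrivial finite-dimensional irreducible module. For all split pairs, and for the quasi-split pair of type $E_6$, we identify the Drinfeld currents with entries of the Gauss factors of the generating matrix. In split type we prove closed current Serre relations for every Cartan entry, including $-3$, and the Borel form of the Wang–Zhang conjecture. This extends Regelskis's theorem for the vector representation in split types B, C, D to all Lie types and all such modules.

## 1. Introduction

### Previous results

MacKay [Ma] and Belliard–Regelskis [BR] defined twisted Yangians in the $J$-presentation for all symmetric pairs. Reflection equation ($R$-matrix) presentations were constructed for classical Lie algebras and the vector representation [Ol, MR, GR]. Their absence beyond classical types is noted in [LZ, §1.1].

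Drinfeld presentations are due to Lu–Wang–Zhang [LWZ1, LWZ2] in split type and Lu–Zhang [LZ] in quasi-split type. They were identified with the $R$-matrix presentations by Gauss decomposition in these cases:

- type AI [LWZ1] and quasi-split type AIII [LZ];
- split types BI, CI, DI, by Regelskis [Re1], who also gave closed current Serre relations for Cartan entries $-1$ and $-2$;
- quasi-split type DI [Re2].

The current Serre relation for the entry $-3$ was left open in [LWZ2, §7].

Lu [Lu1] and Huang–Lu [HL] identified the Drinfeld and $J$-presentations in all quasi-split types and proved triangular estimates for the currents. Lu [Lu2] classified the coideal quantizations of twisted current algebras inside the Yangian and proved their PBW theorem. A sharper form of the estimates was conjectured by Wang and Zhang [Lu1, Conj. 5.2] and proved there for $\mathfrak{sl}_2$; see [Re1, §5.6].

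### What is new

The precise statements are in §3.

- **Theorem A** constructs a universal K-matrix for every Yangian and every involution.
- **Theorem B** gives an $R$-matrix presentation for every symmetric pair and every nontrivial finite-dimensional irreducible module.
- **Theorem C** identifies it with the Drinfeld presentation by Gauss decomposition. This includes split $E_6,E_7,E_8,F_4,G_2$ and quasi-split $E_6$, which are all the quasi-split pairs missing from the list above.
- **Theorem D** gives closed current Serre relations in all split types, including $G_2$.
- **Theorem E** proves the Wang–Zhang estimates in all split types.

Theorems B, C and D together generalize the main theorem of [Re1]. We do not claim a Drinfeld presentation for pairs that are not quasi-split.

## 2. Notation and quoted results

### 2.1. The Yangian

Let $\mathfrak g$ be a complex simple Lie algebra with an invariant form, dual bases $e_\ell,e^\ell$, and Casimir tensor $\Omega=\sum e_\ell\otimes e^\ell$. Let $\theta$ be an automorphism with $\theta^2=1$ and eigenspace decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak p$. Write
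$$\Omega=\Omega_{\mathfrak k}+\Omega_{\mathfrak p},\qquad \Omega^\theta=\Omega_{\mathfrak k}-\Omega_{\mathfrak p},\qquad \mathfrak g[t]^\theta=\mathfrak k[t^2]\oplus t\,\mathfrak p[t^2].$$
Let $C_{\mathfrak k},C_{\mathfrak p}\in U(\mathfrak g)$ be the images of $\Omega_{\mathfrak k},\Omega_{\mathfrak p}$ under multiplication. For a series $M(z)$, the coefficient of $z^{-r}$ is $M^{(r)}$. Numerical subscripts on such series denote tensor legs.

We use the following standard facts [Dr1, CP, GRW]. The Yangian $Y$ is generated by $x$ and $J(x)$, for $x\in\mathfrak g$. The elements $x$ are primitive, and
$$\Delta J(x)=J(x)\otimes1+1\otimes J(x)+\tfrac12[x\otimes1,\Omega].$$
The filtration $F_r$ with $\deg x=0$ and $\deg J(x)=1$ has $\operatorname{gr}Y=U(\mathfrak g[t])$. Subalgebras and tensor powers carry the induced filtrations. The Hopf automorphism $\tau_a$ fixes $x$ and sends $J(x)$ to $J(x)+ax$.

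Define an automorphism $\sigma$ and an anti-automorphism $*$ by
$$\sigma(x)=\theta x,\quad \sigma J(x)=-J(\theta x),\qquad x^*=-x,\quad J(x)^*=-J(x).$$
The first exists because Drinfeld's relations are $\operatorname{Aut}(\mathfrak g)$-invariant and homogeneous modulo 2 in $J$. The second is the antipode composed with a shift. They are commuting filtered involutions, and both reverse the coproduct. Also $\sigma\tau_a=\tau_{-a}\sigma$ and $*\tau_a=\tau_a*$.

The Drinfeld currents of $Y$ are
$$x_i^\pm(u)=\sum_{r\ge0}x^\pm_{i,r}u^{-r-1},\qquad \xi_i(u)=1+\sum_{r\ge0}\xi_{i,r}u^{-r-1},$$
with $[x^+_{i,r},x^-_{j,s}]=\delta_{ij}\xi_{i,r+s}$. The $\xi_{i,r}$ generate a commutative subalgebra $Y^0$.

Normalize root vectors by $(x^+_\alpha,x^-_\alpha)=1$, and let $H$ be the Cartan element with all $\alpha_i(H)=1$. *Height* means eigenvalue of $\operatorname{ad}H$. Let $Y_{\ge0}$ and $Y_{>0}$ be the spans of the elements of nonnegative and positive height. The element
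$$\tilde\xi=J(H)-\tfrac14\sum_{\alpha>0}\operatorname{ht}(\alpha)\{x_\alpha^+,x_\alpha^-\}\in Y^0,$$
where braces denote the anticommutator, satisfies
$$[\tilde\xi,x^\pm_{i,r}]=\pm x^\pm_{i,r+1},\qquad \Delta\tilde\xi=\tilde\xi\otimes1+1\otimes\tilde\xi-\sum_{\alpha>0}\operatorname{ht}(\alpha)\,x^-_\alpha\otimes x^+_\alpha.\tag{1}$$

### 2.2. The universal R-matrix

We quote [Dr1, Thm. 3] and [GTLW, §§1, 7]. There is a unique $R(z)\in1+z^{-1}(Y\otimes Y)[[z^{-1}]]$ such that
$$R(z)\,(\tau_z\otimes1)\Delta(p)=(\tau_z\otimes1)\Delta^{\rm op}(p)\,R(z)\qquad(p\in Y),\tag{2}$$
$$(\Delta\otimes1)R=R_{13}R_{23},\qquad(1\otimes\Delta)R=R_{13}R_{12}.\tag{3}$$
It satisfies $(\tau_a\otimes\tau_b)R(z)=R(z+a-b)$. The coefficient $R^{(r+1)}$ lies in $F_r$ and has symbol $(t_2-t_1)^r\Omega$. The first two coefficients are
$$R^{(1)}=\Omega,\qquad R^{(2)}=(1\otimes J-J\otimes1)\Omega+\tfrac12\Omega^2.\tag{4}$$

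There is a factorization $R=R^+R^0R^-$ with $R^0\in(Y^0\otimes Y^0)[[z^{-1}]]$, in which the two legs of $R^\pm-1$ have heights $(\pm k,\mp k)$ with $k>0$.

Put $R^\sigma(z)=(1\otimes\sigma)R(z)$. The *reflection equation* for a series $M(u)$ is
$$R_{12}(u-v)\,M_1(u)\,R^\sigma_{12}(u+v)\,M_2(v)=M_2(v)\,R^\sigma_{12}(u+v)\,M_1(u)\,R_{12}(u-v).\tag{RE}$$
Here $M$ may have a further leg in an algebra $A$, shared by $M_1$ and $M_2$.

Such identities are read one total degree in $(u,v)$ at a time. Each degree is a finite identity between homogeneous rational functions. It may therefore be checked, or used, after expansion in any domain.

### 2.3. Twisted Yangians

For $\theta\ne1$, let $Y^J\subset Y$ be the subalgebra generated by $\mathfrak k$ and the elements $J(x)-\frac14[x,C_{\mathfrak k}]$ with $x\in\mathfrak p$.

A quasi-split involution has the form $\theta(x_i^\pm)=-x^\mp_{i'}$, where $i\mapsto i'$ is a diagram involution. It is *split* if $i'=i$ for all $i$. Its twisted Yangian $Y^\imath$ in the Drinfeld presentation has generating series
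$$b_i(u)=\sum_{r\ge0}b_{i,r}u^{-r-1},\qquad h_i(u)=1+\sum_{r\ge0}h_{i,r}u^{-r-1}.$$

We use the following result of [Lu1, Thms. B, C] and, for $G_2$ and non-split pairs, [HL].

**(Q)** *Let $\theta$ be quasi-split, excluding the non-split case for $\mathfrak{sl}_{2m+1}$. There is an isomorphism $Y^\imath\cong Y^J$ under which*
$$b_i(u)\equiv x^-_{i'}(-u),\qquad h_i(u)\equiv\xi_i(u)\xi_{i'}(-u)\pmod{Y_{>0}}.$$
*In the split case, the element $\Theta=2\tilde\xi+\sum_{\alpha>0}\operatorname{ht}(\alpha)(x_\alpha^+)^2$ is a linear combination of the $h_{i,1}$. Moreover $b_{i,0}=x_i^+-x_i^-$ and $[\Theta,b_{i,r}]=2b_{i,r+1}$.*

We need the defining relations only in the split case [LWZ2, Lu1]. Let $c_{ij}=(\alpha_i,\alpha_j)=d_ia_{ij}$, where $(a_{ij})$ is the Cartan matrix. Set $h_{i,-1}=1$, and $h_{i,r}=0$ for $r$ even or $r<-1$. The relations are
$$[h_{i,r},h_{j,s}]=0,\tag{5}$$
$$[h_{i,r+1},b_{j,s}]-[h_{i,r-1},b_{j,s+2}]=c_{ij}\{h_{i,r-1},b_{j,s+1}\}+\tfrac14c_{ij}^2[h_{i,r-1},b_{j,s}],\tag{6}$$
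$$[b_{i,r+1},b_{j,s}]-[b_{i,r},b_{j,s+1}]=\tfrac12c_{ij}\{b_{i,r},b_{j,s}\}-2\delta_{ij}(-1)^sh_{i,r+s+1},\tag{7}$$
and the finite Serre relations. With $D=\operatorname{ad}b_{i,0}$, the latter say that $b_{j,0}$ is killed by
$$D,\qquad D^2+d_i,\qquad D^3+4d_iD,\qquad D^4+10d_iD^2+9d_i^2\tag{8}$$
for $a_{ij}=0,-1,-2,-3$ respectively. In rank one, ordered monomials in the $b_r$ and $h_{2r+1}$ form a basis [LWZ2, Thm. B].

## 3. Statement of results

**Theorem A.** *For every $(\mathfrak g,\theta)$ there is a unique $K(z)\in1+z^{-1}Y[[z^{-1}]]$ such that*
$$K(z)^*=K(z),\qquad\Delta K(z)=K_1(z)\,R^\sigma(2z)\,K_2(z).\tag{9}$$
*Put $S(u)=R(u)K_1(u)R^\sigma(u)$. Let $B\subset Y$ be the subalgebra generated by the second legs of the coefficients of $S(u)$. Then:*

1. *$K$ and $S$ satisfy (RE).*
2. *$\Delta B\subset B\otimes Y$, and $\tau_z(b)K(z)=K(z)\,\tau_z\sigma(b)$ for all $b\in B$.*
3. *$\operatorname{gr}B=U(\mathfrak g[t]^\theta)$, and $B=Y^J$ if $\theta\ne1$.*

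Now let $\rho:Y\to\operatorname{End}V$ be a finite-dimensional irreducible representation with $\dim V>1$. Put $K_V=\rho(K)$ and $S_V=(\rho\otimes1)S$.

Define $X(V,\theta)$ to be the algebra generated by the entries of the coefficients of a matrix $\mathcal S(u)=1+\sum_{r\ge1}\mathcal S^{(r)}u^{-r}$ on $V$, subject to (RE) with $R$ and $R^\sigma$ evaluated on $V\otimes V$. These two matrices are rational up to scalar factors [Dr1, Thm. 4], and the factors cancel in (RE).

Let $SX(V,\theta)$ be the subalgebra fixed by all automorphisms $\mathcal S(u)\mapsto f(u)\mathcal S(u)$ with $f\in1+u^{-1}\mathbb C[[u^{-1}]]$.

**Theorem B.** *For every $(\mathfrak g,\theta,V)$, the assignment $\mathcal S(u)\mapsto\gamma(u)S_V(u)$, where $\gamma(u)=1+\sum_{r\ge1}\gamma_ru^{-r}$, defines an isomorphism*
$$\Phi:X(V,\theta)\to B\otimes\mathbb C[\gamma_1,\gamma_2,\dots].$$
*It restricts to an isomorphism $SX(V,\theta)\cong B$.*

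For the vector representation in types B, C, D, the algebra $X(V,\theta)$ is the extended twisted Yangian of [Re1]. In the notation of that paper, $\mathcal S(u)=S(-u)G^{-1}$.

Grade $\operatorname{End}V$ by height. For any algebra $A$, every $M\in1+u^{-1}(\operatorname{End}V\otimes A)[[u^{-1}]]$ has a unique *Gauss decomposition* $M=M^+M^0M^-$ in this group, found order by order. In the first leg, $M^0$ has height zero, $M^+-1$ has positive heights, and $M^--1$ has negative heights. Write $M^\pm_{[1]}$ for the component of $M^\pm$ of height $\pm1$.

**Theorem C.** *Let $\theta$ be as in (Q). There is an isomorphism $Y^\imath\cong SX(V,\theta)$ under which*
$$\mathcal S^-_{[1]}(u)=\sum_{i,r}\rho(x^-_{i,r})\otimes\frac{\partial_u^r}{r!}b_i(u),\qquad\mathcal S^+_{[1]}(u)=\sum_{i,r}\rho(x^+_{i,r})\otimes\frac{\partial_u^r}{r!}\big(b_{i'}(-u)\big).\tag{10}$$
*Suppose $\mu$ and $\lambda=\mu+\alpha_i$ are weights of $V$ of multiplicity one. Put $a=\rho(\tilde\xi)_{\lambda\lambda}-\rho(\tilde\xi)_{\mu\mu}$. Then $\rho(x_i^-)_{\mu\lambda}\ne0$, and*
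$$\mathcal S^-_{\mu\lambda}(u)=\rho(x_i^-)_{\mu\lambda}\,b_i(u+a),\qquad\mathcal S^0_{\lambda\lambda}(u)\,\mathcal S^0_{\mu\mu}(u)^{-1}=\frac{(K_V^0)_{\lambda\lambda}(u)}{(K_V^0)_{\mu\mu}(u)}\,h_i(u+a).\tag{11}$$

Formula (10) determines $b_i(u)$ for every $V$, by a triangular system, because $\rho(x_i^-)\ne0$. A pair $\mu,\lambda$ as in (11) exists at every node for the vector representations. It also exists at every node for the modules of dimensions $7,26,27,56,249$ in types $G_2,F_4,E_6,E_7,E_8$.

### The Serre relations

Let $\theta$ be split and fix $i\ne j$. Put $n=-a_{ij}$, $d=d_i$ and $h(z)=h_i(z)$. For a polynomial $f=\sum f_rx^r$ put $b[f]=\sum f_rb_{i,r}$.

Let $y$ be a central variable, let $y_\pm=y\pm nd/2$, and let $Z$ be a symbol. For $p,q$ polynomials in the generators at node $i$, we *evaluate* $y^s\,pZq$ as $p\,b_{j,s}\,q$. Thus $Z/(u-y)$ evaluates to $b_j(u)$.

Let $\operatorname{Res}$ denote the coefficient of $z^{-1}$ in the expansion at $z=\infty$. Given $f$, set
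$$\beta=b[f],\qquad w(z)=d\,z\,f(z)f(-z),\qquad\varphi(x)=\frac{z^2-(x-d)^2}{z^2-(x+d)^2},$$
$$\eta_L=\operatorname{Res}\frac{w(z)h(z)}{z^2-y_+^2},\qquad\eta_R=\operatorname{Res}\frac{w(z)h(z)}{z^2-y_-^2},\qquad\eta_M=\operatorname{Res}\frac{w(z)\varphi(y_-)h(z)}{z^2-y_-^2},$$
$$\zeta=d\operatorname{Res}\frac{w(z)}{z^2-y_-^2}\;b\!\left[f(x)\frac{\varphi(x)-\varphi(y_-)}{x-y_-}\right]h(z).$$
Define $P_0=Z$ and
$$\begin{aligned}P_1&=[\beta,Z],\\P_2&=[\beta,P_1]+nZ\eta_R,\\P_3&=[\beta,P_2]+(n-1)(\eta_LP_1+P_1\eta_R),\\P_4&=[\beta,P_3]+(n-2)\big(\eta_LP_2+P_2\eta_M+P_2\eta_R-(n-1)P_1\zeta\big).\end{aligned}\tag{12}$$

**Theorem D.** *For every $f\in\mathbb C[x]$, the series $P_{n+1}/(u-y)$ evaluates to zero in $Y^\imath$. These relations and (5)–(7) are defining relations of $Y^\imath\cong SX(V,\theta)$ in every split type.*

To write this in currents, put $f=\sum_{k=1}^{n+1}\epsilon_k/(v_k-x)$ and take the coefficient of $\epsilon_1\cdots\epsilon_{n+1}$. Then $\beta=\sum\epsilon_kb_i(v_k)$, and the leading term is
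$$\operatorname{Sym}_{v_1,\dots,v_{n+1}}[b_i(v_1),[\dots,[b_i(v_{n+1}),b_j(u)]\dots]].$$
Each residue has the form $\operatorname{Res}f(z)f(-z)G(z)$ with $G$ an odd series in $z^{-1}$. It equals
$$\sum_{k,l}\epsilon_k\epsilon_l\,\frac{G(v_k)+G(v_l)}{v_k+v_l}.$$
Rational functions of $x$ and $y$ become shifted currents by partial fractions. Thus the relation is a finite expression in currents.

For $n=1,2$ one recovers the two Serre relations of [Re1]. The series $x_{ij}(v,u)$ there is the evaluation of $-2d\,v\,Zh(v)/\big((v^2-y_-^2)(u-y)\big)$. The case $n=3$ is the new relation for $G_2$.

### The Borel estimates

Let $Y^{\mathfrak b}$ be generated by all $x^+_{i,r}$ and $\xi_{i,r}$. Let $Q_+$ be the set of nonzero sums of simple roots. A set of weights as a subscript denotes the sum of those weight spaces.

**Theorem E.** *In every split type,*
$$\begin{aligned}h_i(u)&\equiv\xi_i(u)\xi_i(-u)&&\bmod Y^{\mathfrak b}_{Q_+},\\\Delta h_i(u)&\equiv h_i(u)\otimes\xi_i(u)\xi_i(-u)&&\bmod B\otimes Y^{\mathfrak b}_{Q_+},\\b_i(u)&\equiv\tfrac12\{x_i^+(u),\xi_i(-u)\}+x_i^-(-u)&&\bmod Y^{\mathfrak b}_{\alpha_i+Q_+},\\\Delta b_i(u)&\equiv b_i(u)\otimes\xi_i(-u)+1\otimes b_i(u)&&\bmod B\otimes Y^{\mathfrak b}_{Q_+}.\end{aligned}$$

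With $Y$ in place of $Y^{\mathfrak b}$, these four congruences are [Lu1, Thm. C], extended to $G_2$ in [HL].

## 4. Proof of Theorem A

Coproduct identities like (9) occur for universal K-matrices of quantum groups [BK, AV] and for Mudrov's universal S-matrix [Mu]. The formula for $S$ is Sklyanin's [Sk]. We solve (9) by a cohomological induction in the style of Drinfeld, in which the symmetry $*$ removes both the obstruction and the ambiguity.

**Lemma 1.** *We have $R^\sigma_{21}=R^\sigma=(*\otimes*)R^\sigma$, and*
$$(\Delta\otimes1)R^\sigma=R^\sigma_{13}R^\sigma_{23},\quad(1\otimes\Delta)R^\sigma=R^\sigma_{12}R^\sigma_{13},\quad(\tau_a\otimes\tau_b)R^\sigma(z)=R^\sigma(z+a+b).$$

*Proof.* The displayed identities follow from those for $R$, since $\sigma$ reverses the coproduct and the shifts.

The series $(*\otimes*)R$ satisfies (2) and (3), because $*$ reverses both product and coproduct and commutes with shifts. So it equals $R$.

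The series $R'=(\sigma\otimes\sigma)R_{21}$ satisfies (3). Applying $\sigma\otimes\sigma$ and the flip to (2) gives
$$R'(z)\,(1\otimes\tau_{-z})\Delta(p)=(1\otimes\tau_{-z})\Delta^{\rm op}(p)\,R'(z)\qquad(p\in Y).$$
Replacing $p$ by $\tau_zp$ gives (2) for $R'$. So $R'=R$. These two equalities give the first assertion. ∎

For $p\in Y$ and $D\in Y\otimes Y$ put
$$\delta p=\Delta p-p\otimes1-1\otimes p,\qquad D^\dagger=(*\otimes*)D_{21},$$
$$\delta D=D\otimes1+(\Delta\otimes1)D-1\otimes D-(1\otimes\Delta)D.$$
Then $\delta\delta p=0$ and $(\delta p)^\dagger=\delta(p^*)$.

**Lemma 2.** *Let $D\in F_m(Y\otimes Y)$ satisfy $\delta D=0$ and $D^\dagger=D$. There is a unique $p\in Y$ with $p^*=p$ and $\delta p=D$. It lies in $F_m$.*

*Proof.* The symbol $\bar D$ is a 2-cocycle of the coalgebra $U(\mathfrak g[t])$. By [Dr2, Prop. 2.2], every such cocycle has the form $\delta q+\omega$ with $\omega\in\Lambda^2\mathfrak g[t]$. We may take $q$ and $\omega$ of degree $m$.

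The map $\operatorname{gr}(*)$ is $-1$ on $\mathfrak g[t]$, so $\omega^\dagger=-\omega$. Hence
$$\bar D=\tfrac12(\bar D+\bar D^\dagger)=\delta\big(\tfrac12(q+q^*)\big).$$
Lift $\frac12(q+q^*)$ to a $*$-invariant element of $F_m$, subtract its coboundary from $D$, and induct on $m$.

For uniqueness, suppose $p^*=p$ and $\delta p=0$. The symbol of $p$ is primitive, so $*$ both fixes and negates it. Hence $p=0$. ∎

**Construction of $K$.** Suppose that $\hat K=1+\sum_{r<m}K^{(r)}z^{-r}$ is $*$-invariant, that $K^{(r)}\in F_{r-1}$, and that
$$\hat K_1R^\sigma(2z)\hat K_2-\Delta\hat K=Dz^{-m}+O(z^{-m-1}).$$
This holds for $m=1$. The element $D$ is a coefficient of $\hat K_1R^\sigma(2z)\hat K_2$. So $D\in F_{m-1}$, and $D^\dagger=D$ by Lemma 1.

Put $W=\hat K_1R^\sigma_{12}\hat K_2R^\sigma_{13}R^\sigma_{23}\hat K_3$, with each $R^\sigma$ taken at $2z$. Since $\hat K_2$ commutes with $R^\sigma_{13}$, Lemma 1 gives, modulo $z^{-m-1}$,
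$$(\Delta\otimes1)\Delta\hat K\equiv W-\big(D\otimes1+(\Delta\otimes1)D\big)z^{-m},$$
$$(1\otimes\Delta)\Delta\hat K\equiv W-\big(1\otimes D+(1\otimes\Delta)D\big)z^{-m}.$$
Thus $\delta D=0$. Equation (9) in order $m$ says that $K^{(m)}$ is $*$-invariant and $\delta K^{(m)}=D$. By Lemma 2 there is exactly one solution, and $K^{(m)}\in F_{m-1}$.

For $m=1$ we have $D=\frac12\Omega^\theta$, so $K^{(1)}=\frac14(C_{\mathfrak k}-C_{\mathfrak p})$. The series $\tau_aK(z-a)$ also solves (9), so $\tau_aK(z)=K(z+a)$.

**Part 1.** Apply (2), with parameter $v$, to the second leg of $R^\sigma(u)$:
$$R_{23}(v)R^\sigma_{12}(u+v)R^\sigma_{13}(u)=R^\sigma_{13}(u)R^\sigma_{12}(u+v)R_{23}(v).$$
Using this at $u=v=z$, we get
$$(\Delta\otimes1)S(z)=R_{13}K_1\,R_{23}R^\sigma_{12}(2z)R^\sigma_{13}\,K_2R^\sigma_{23}=S_{13}(z)R^\sigma_{12}(2z)S_{23}(z),$$
where omitted arguments equal $z$. Also $(\tau_a\otimes1)S(z)=S(z+a)$.

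Now apply (2), with parameter $a$, to the first leg of $S(v)$:
$$R_{12}(a)S_{13}(v+a)R^\sigma_{12}(2v+a)S_{23}(v)=S_{23}(v)R^\sigma_{12}(2v+a)S_{13}(v+a)R_{12}(a).$$
This is (RE) with $u=v+a$. The same argument applies to $K$, using (9).

**Part 2.** By (3) and Lemma 1, $(1\otimes\Delta)S=R_{13}S_{12}R^\sigma_{13}$. Hence $\Delta B\subset B\otimes Y$. Expanded for $|u|\gg|v|$, equation (RE) for $K$ reads
$$(1\otimes\tau_v)S(u)\cdot K_2(v)=K_2(v)\cdot(1\otimes\tau_v\sigma)S(u).$$
This is the intertwining relation on the generators of $B$.

**Part 3.** By §2.2, $S^{(r+1)}\in Y\otimes F_r$. Its image in $Y\otimes\operatorname{gr}_rY$ is
$$\sum_\ell e_\ell\otimes\big(e^\ell+(-1)^r\theta e^\ell\big)t^r+\delta_{r0}\,K^{(1)}\otimes1.\tag{13}$$
Hence $\operatorname{gr}B\supset U(\mathfrak g[t]^\theta)$.

Conversely, let $b\in B\cap F_r$. The coefficient of $z^k$ in $\tau_z(b)$ lies in $F_{r-k}$, and $K^{(k)}\in F_{k-1}$. So the $z^0$ term of the intertwining relation gives $b-\sigma b\in F_{r-1}$. Thus $\operatorname{gr}\sigma$ fixes $\operatorname{gr}B$ pointwise.

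The algebra $\operatorname{gr}B$ is a right coideal in the cocommutative Hopf algebra $U(\mathfrak g[t])$, so it is a sub-bialgebra. By the Milnor–Moore theorem it is generated by its primitive elements. These are fixed by $\operatorname{gr}\sigma$, so they lie in $\mathfrak g[t]^\theta$. Hence $\operatorname{gr}B=U(\mathfrak g[t]^\theta)$.

By (13), $\mathfrak k\subset B$. The element $K^{(1)}-\frac12C_{\mathfrak k}$ commutes with $\mathfrak g$. Using (4), we find modulo $Y\otimes U(\mathfrak k)$ that
$$\begin{aligned}S^{(2)}&\equiv2(1\otimes J)\Omega_{\mathfrak p}+[\Omega_{\mathfrak p},\Omega_{\mathfrak k}]+\tfrac12[\Omega_{\mathfrak p},C_{\mathfrak k}\otimes1]\\&=2(1\otimes J)\Omega_{\mathfrak p}-\tfrac12[\Omega_{\mathfrak p},1\otimes C_{\mathfrak k}].\end{aligned}$$
The last equality holds because $\Omega_{\mathfrak p}$ commutes with $\Delta C_{\mathfrak k}$. Thus $Y^J\subset B$. For $\theta\ne1$, the spaces $\mathfrak k$ and $t\mathfrak p$ generate $\mathfrak g[t]^\theta$, since $[\mathfrak p,\mathfrak p]=\mathfrak k$ and $[\mathfrak k,\mathfrak p]=\mathfrak p$. So $Y^J=B$. ∎

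## 5. Proof of Theorem B

We compare associated graded algebras, as Wendlandt [We] does in the untwisted case. Since $\dim V>1$, the algebra $\mathfrak g$ acts faithfully, and we view it inside $\operatorname{End}V$. In this section $R$, $R^\sigma$ and $J(x)$ are evaluated in $V$.

**Lemma 3.** *If $m\in\operatorname{End}V$ and $m\otimes1+1\otimes m$ commutes with $R(z)$, then $m\in\mathfrak g\oplus\mathbb C$.*

*Proof.* Project the first leg of $[\Omega,m\otimes1+1\otimes m]=0$ to $(\operatorname{End}V)/\mathfrak g$. This gives $[\mathfrak g,m]\subset\mathfrak g$. Derivations of $\mathfrak g$ are inner and $R$ is $\mathfrak g$-invariant. So after subtracting an element of $\mathfrak g$ we may assume $[\mathfrak g,m]=0$.

By (4),
$$\sum_\ell[J(e_\ell),m]\otimes e^\ell=\sum_\ell e_\ell\otimes[J(e^\ell),m].$$
So $x\mapsto[J(x),m]$ maps $\mathfrak g$ to $\mathfrak g$. It is equivariant, hence multiplication by a scalar $c$. For $x,x'\in\mathfrak g$,
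$$c\operatorname{tr}(xx')=\operatorname{tr}\big(J(x)[m,x']\big)=0.$$
So $c=0$, and $m$ commutes with $\rho(Y)$. By Schur's lemma it is a scalar. ∎

By Theorem A, $\Phi$ is a homomorphism. Write $X=X(V,\theta)$ and set $\deg\mathcal S^{(r)}=\deg\gamma_r=r-1$. Then $\Phi$ is filtered.

Let $N^r\in\operatorname{End}V\otimes\operatorname{gr}_rX$ be the image of $\mathcal S^{(r+1)}-K_V^{(r+1)}$, and put $N(u)=\sum_{r\ge0}N^ru^{-r-1}$. The entries of the $N^r$ generate $\operatorname{gr}X$. Subtract (RE) for $K_V$ from (RE) for $\mathcal S$. We expand the difference in three ways.

(i) Put $u=v+a$ and expand in $v^{-1}$. The coefficient of $v^{-r-1}$, modulo $F_{r-1}X$, is
$$[R(a),N^r_1+N^r_2]=0.$$
By Lemma 3, $N^r\in(\mathfrak g\oplus\mathbb C)\otimes\operatorname{gr}_rX$.

(ii) Put $u=a-v$ and do the same. This gives
$$[R^\sigma(a),(-1)^rN^r_1+N^r_2]=0.$$
Take the coefficient of $a^{-1}$. For $x\in\mathfrak g$, the tensor $\Omega^\theta$ commutes with $\theta x\otimes1+1\otimes x$. So it commutes with $(-1)^rx\otimes1+1\otimes x$ only if $\theta x=(-1)^rx$. Hence
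$$N^r\in(\mathfrak g_r\oplus\mathbb C)\otimes\operatorname{gr}_rX,$$
where $\mathfrak g_r=\mathfrak k$ for even $r$ and $\mathfrak g_r=\mathfrak p$ for odd $r$.

(iii) Expand for $|u|\gg|v|$ and take the coefficient of $u^{-r-1}v^{-s-1}$ modulo $F_{r+s-1}X$. It shows that $[N_1^r,N_2^s]$ is the corresponding coefficient of
$$\frac{[N_1(u)+N_2(v),\Omega]}{u-v}+\frac{[N_2(v)-N_1(u),\Omega^\theta]}{u+v}.$$
So the span of the entries of all the $N^r$ is closed under commutators.

Choose bases of the spaces $\mathfrak g_r\oplus\mathbb C$. By (i)–(iii), ordered monomials in the coordinates of the $N^r$ span $\operatorname{gr}X$. By (13),
$$(\operatorname{gr}\Phi)(N^r)=\sum_\ell e_\ell\otimes\big(e^\ell+(-1)^r\theta e^\ell\big)t^r+1\otimes\gamma_{r+1}.$$
So these coordinates map to a basis of $\mathfrak g[t]^\theta\oplus\bigoplus_r\mathbb C\gamma_r$. By Theorem A(3), the spanning monomials map to a PBW basis. Hence $\operatorname{gr}\Phi$ is bijective, and so is $\Phi$.

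Under $\Phi$, the automorphism attached to $f$ fixes $B$ and sends $\gamma(u)$ to $f(u)\gamma(u)$. This action is transitive on the values of $(\gamma_1,\gamma_2,\dots)$, so its invariants are exactly $B$. ∎

## 6. Proof of Theorem C

Identify $Y^\imath=B=SX(V,\theta)$ by (Q) and Theorems A and B. Then $\mathcal S^\pm=S_V^\pm$ and $\mathcal S^0=\gamma S_V^0$. So it suffices to prove the formulas for $S_V$, whose Gauss factors have entries in $B$.

**Step 1: three observations.** The automorphism $\sigma$ reverses heights, while $\operatorname{gr}\sigma$ fixes $\operatorname{gr}B$. Hence
$$B\cap Y_{>0}=0.\tag{14}$$

We have $\sigma\tilde\xi=\tilde\xi$, because $\theta H=-H$. By (1) and $\xi_{i,r}=[x^+_{i,r},x^-_{i,0}]$, it follows that
$$\sigma x_i^\pm(u)=x^\mp_{i'}(-u),\qquad\sigma\xi_i(u)=\xi_{i'}(-u).\tag{15}$$

The Hopf automorphism $(-1)^{\rm ht}$ commutes with $\sigma$ and $*$, and its tensor square fixes $R$. By uniqueness it fixes $K$. So $K_V$ has only even heights, and $(K_V)^\pm_{[1]}=0$.

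**Step 2: the Gauss factors of $T=(\rho\otimes1)R$.** We follow the method of [GTLW]. Put
$$\square=\rho(\tilde\xi+uH)\otimes1+1\otimes\tilde\xi,\qquad\mathsf r^\pm=-\sum_{\alpha>0}\operatorname{ht}(\alpha)\,\rho(x^\pm_\alpha)\otimes x^\mp_\alpha.$$
By (1) and (2), $T(\square+\mathsf r^-)=(\square+\mathsf r^+)T$. Equivalently,
$$T^0T^-(\square+\mathsf r^-)(T^0T^-)^{-1}=(T^+)^{-1}(\square+\mathsf r^+)T^+.$$
In the first leg, the left side has heights $\le0$ and the right side has heights $\ge0$. So both equal $\square$. Since $T^0$ commutes with $\square$, we get
$$[\square,T^\pm_{[1]}]=\pm\sum_i\rho(x_i^\pm)\otimes x_i^\mp.$$

On height $\pm1$ the operator $\operatorname{ad}\square=\pm u+O(1)$ is injective. Encode $\rho(x^\pm_{i,r})\otimes x^\mp_{i,s}$ by $t_1^rt_2^s$. Then $\operatorname{ad}\square$ acts as multiplication by $\pm(u+t_1-t_2)$. The solution is therefore the expansion of $1/(u+t_1-t_2)$, namely
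$$T^\pm_{[1]}=\sum_{i,r}\rho(x^\pm_{i,r})\otimes\frac{\partial_u^r}{r!}x_i^\mp(u).\tag{16}$$

Next, $T$ commutes with $e=\rho(x_i^+)\otimes1+1\otimes x_i^+$. Take the height one component of $T^0T^-e\,(T^0T^-)^{-1}=(T^+)^{-1}e\,T^+$ and use (16):
$$T^0\big(\rho(x_i^+)\otimes1\big)(T^0)^{-1}=\sum_r\rho(x^+_{i,r})\otimes\frac{\partial_u^r}{r!}\xi_i(u).$$

Let $\mu,\lambda$ be as in the theorem. By $\mathfrak{sl}_2$-theory, the matrix entries of $x_i^\pm$ between these weight spaces are nonzero. By (1), those of $x^\pm_{i,r}$ are $a^r$ times them. Hence
$$T^0_{\lambda\lambda}(u)=\xi_i(u+a)\,T^0_{\mu\mu}(u).\tag{17}$$

**Step 3: the Gauss factors of $S_V$.** Let $\sigma$ act on second legs. Then
$$S_V=T^+M\,\sigma(T^-),\qquad M=T^0T^-K_V\,\sigma(T^+)\,\sigma(T^0).$$
The entries of $M$, and hence of its Gauss factors, lie in $Y_{\ge0}$. By uniqueness,
$$S_V^+=T^+M^+,\qquad S_V^0=M^0,\qquad S_V^-=M^-\sigma(T^-).$$

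Modulo the ideal $Y_{>0}$ of $Y_{\ge0}$ we have $M\equiv T^0K_V\sigma(T^0)$. Therefore
$$M^+\equiv T^0K_V^+(T^0)^{-1},\qquad M^0\equiv T^0K_V^0\sigma(T^0),\qquad M^-\equiv\sigma(T^0)^{-1}K_V^-\sigma(T^0).$$
By Step 1, $M^\pm_{[1]}\equiv0$. So $(S_V)^+_{[1]}\equiv T^+_{[1]}$ and $(S_V)^-_{[1]}\equiv\sigma(T^-_{[1]})$.

By (15), (16) and (Q), the identities (10) hold modulo $Y_{>0}$. Both sides have entries in $B$, so they hold exactly by (14). The first formula in (11) is a matrix entry of (10).

Finally, $T^0$ preserves the weight spaces of $V$ and has entries in the commutative algebra $Y^0$. By (15) and (17),
$$(S_V^0)_{\lambda\lambda}(S_V^0)_{\mu\mu}^{-1}\equiv\frac{(K_V^0)_{\lambda\lambda}}{(K_V^0)_{\mu\mu}}\,\xi_i(u+a)\,\xi_{i'}(-u-a).$$
Now (Q) and (14) give the second formula in (11). ∎

## 7. Proof of Theorem D

We embed the bimodule generated by $Z$ in a shifted rank one algebra, where the Serre relation follows from a Riccati equation. Shift homomorphisms are a standard tool for shifted Yangians; see [LWW] for the twisted case. We prove what we need about them.

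Let $\mathcal A$ be the rank one algebra with generators $b_r,h_r$ and relations (5)–(7) at the node $i$. Relations (6) and (7) are equivalent to
$$h(z)\,b[f]=b[\varphi f]\,h(z),\tag{18}$$
$$[b[xf],b[g]]-[b[f],b[xg]]=d\{b[f],b[g]\}-2\operatorname{Res}zf(z)g(-z)h(z)\tag{19}$$
for all polynomials $f,g$.

**Step 1: a shifted algebra.** Define $\tilde{\mathcal A}$ like $\mathcal A$, but with $h_{-1}$ a central generator instead of $1$. Filter it by $\deg b_r=\deg h_r=r+1$.

The associated graded algebra is commutative. Indeed, (6) and induction on $r$ show that $[h_r,b_s]$ has lower degree. Modulo lower degree, (7) gives $[b_r,b_s]\equiv[b_s,b_r]$, so this commutator also has lower degree. Thus ordered monomials span $\tilde{\mathcal A}$.

They are also linearly independent. The algebra $\tilde{\mathcal A}$ has a grading in which each $b_r$ has degree 1 and each $h_r$ has degree 2. On setting $h_{-1}=1$, distinct ordered monomials of a fixed degree become distinct PBW monomials of $\mathcal A$.

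By (6) with $r=0$, the element $h_1$ is central modulo $h_{-1}$. Put
$$\mathcal A'=\tilde{\mathcal A}/(h_{-1},\,h_1+1),$$
and mark its generators with primes. It satisfies (18) and (19), with $h'(z)=-z^{-2}+O(z^{-4})$. We have successively specialized two central PBW generators, so $\operatorname{gr}\mathcal A'$ is the polynomial ring in $b'_0,b'_1,\dots$ and $h'_3,h'_5,\dots$.

By (18) and (19), there are $\mathbb C[y]$-algebra homomorphisms $\psi_\pm:\mathcal A[y]\to\mathcal A'[y]$ given by
$$\psi_\pm(b[f])=b'[(x-y_\pm)f],\qquad\psi_\pm(h(z))=(y_\pm^2-z^2)\,h'(z).$$
Give $y$ degree zero. The symbols of $b_0'$, $\psi_-(b_r)$ and $\psi_-(h_{2r+1})$ are $b'_0$, $b'_{r+1}$ and $-h'_{2r+3}$. These are algebraically independent over $\mathbb C[y]$. Hence, for $p_k\in\mathcal A[y]$,
$$\sum_k(b'_0)^k\,\psi_-(p_k)=0\quad\Longrightarrow\quad p_k=0\text{ for all }k.\tag{20}$$

**Step 2: a universal bimodule.** Write $P_k^\circ$ for $P_k$ with $f=1$. In that case $\eta_L=\eta_M=\eta_R=d$ and $\zeta=0$. So $P_k^\circ$ is a monic polynomial of degree $k$ in $\operatorname{ad}b_0$, applied to $Z$. For $k=n+1$ it is the polynomial in (8).

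Let $\mathcal M$ be the $\mathcal A[y]$-bimodule, with $y$ central, generated by $Z$ subject to
$$\begin{gathered}(z^2-y_-^2)\,h(z)Z=(z^2-y_+^2)\,Zh(z),\\b[(x-y_-)g]\,Z=Z\,b[(x-y_+)g]\quad(g\in\mathbb C[x]),\qquad P^\circ_{n+1}=0.\end{gathered}\tag{21}$$

Evaluation is well defined on $\mathcal M$. Indeed, multiplied by $y^s$, the first two relations evaluate to (6) and (7). The third evaluates to the finite Serre relation with $b_{j,s}$ in place of $b_{j,0}$.

To see that this last relation holds, note that $[h_{k,1},b_{l,s}]=2c_{kl}b_{l,s+1}$ by (6). Since $(c_{kl})$ is invertible, some linear combination of the operators $\operatorname{ad}h_{k,1}$ kills $b_{i,0}$ and sends each $b_{j,s}$ to $b_{j,s+1}$. Apply it $s$ times to the finite Serre relation.

We claim that
$$\mathcal M=\sum_{k=0}^nP_k^\circ\,\mathcal A[y].\tag{22}$$
Let $\mathcal A_0$ be the subalgebra generated by $y$, the $h_r$ and the $b_{r+1}-y_-b_r$. Since $\operatorname{gr}\mathcal A[y]$ is commutative, $\mathcal A[y]=\sum_kb_0^k\mathcal A_0$. By (21), $\mathcal A_0Z\subset Z\mathcal A[y]$. Hence
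$$\mathcal M=\sum_kb_0^kZ\,\mathcal A[y]=\sum_k\big((\operatorname{ad}b_0)^kZ\big)\mathcal A[y].$$
Together with $P^\circ_{n+1}=0$, this proves (22).

**Step 3: the computation.** Make $\mathcal A'[y]$ a bimodule, with left action through $\psi_+$ and right action through $\psi_-$. The element $1$ satisfies the first two relations in (21). We compute the expressions (12) in this bimodule with $Z=1$.

Put
$$E=d\,b'[f],\qquad\eta=-\operatorname{Res}w(z)h'(z).$$
The definitions give
$$\psi_+(\eta_L)=\psi_-(\eta_R)=\eta,\qquad\psi_+(\beta)=\psi_-(\beta)-nE.$$
Relation (19) in $\mathcal A'$, with $g=f$, gives the Riccati equation
$$[\psi_-(\beta),E]=E^2+\eta.$$
Hence the bimodule commutator with $\beta$ acts on powers of $E$ by
$$\psi_+(\beta)E^k-E^k\psi_-(\beta)=(k-n)E^{k+1}+\sum_{l=0}^{k-1}E^l\eta E^{k-1-l}.\tag{23}$$

By (18), $\eta E=-d\operatorname{Res}w(z)\,b'[\varphi f]\,h'(z)$. Writing $\varphi(x)=\varphi(y_-)+(\varphi(x)-\varphi(y_-))$, we obtain
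$$\eta E=E\,\psi_-(\eta_M)+\psi_-(\zeta).\tag{24}$$

From (12) and (23) we get, successively,
$$P_1=-nE,\qquad P_2=n(n-1)E^2,\qquad P_3=-n(n-1)(n-2)E^3.$$
By (24), the expression multiplying $n-2$ in the definition of $P_4$ equals
$$n(n-1)\big(\eta E^2+E\eta E+E^2\eta\big).$$
One more use of (23) gives
$$P_4=n(n-1)(n-2)(n-3)E^4.$$
Thus $P_{n+1}=0$ in $\mathcal A'[y]$, for every $f$ and each $n\in\{0,1,2,3\}$.

**Step 4: conclusion.** The case $f=1$ of Step 3 shows that $Z\mapsto1$ defines a bimodule map $\chi:\mathcal M\to\mathcal A'[y]$. For $k\le n$, it sends $P_k^\circ$ to a nonzero scalar multiple of $(b_0')^k$. By (20) and (22), $\chi$ is injective.

Therefore $P_{n+1}=0$ in $\mathcal M$ for every $f$, and $y^sP_{n+1}$ evaluates to zero in $Y^\imath$ for all $s$. The case $f=1$, $s=0$ is the finite Serre relation. So these relations, with (5)–(7), present $Y^\imath$. ∎

## 8. Proof of Theorem E

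The four congruences are known with $Y$ in place of $Y^{\mathfrak b}$. It suffices to prove
$$\Delta h_{i,r}\in Y\otimes Y^{\mathfrak b},\qquad\Delta b_{i,r}+(-1)^r\,1\otimes x^-_{i,r}\in Y\otimes Y^{\mathfrak b}.\tag{25}$$
Indeed, the counit on the first leg then shows that $h_i(u)$ and $b_i(u)-x_i^-(-u)$ have coefficients in $Y^{\mathfrak b}$. So each error term lies in $Y^{\mathfrak b}$ or $Y\otimes Y^{\mathfrak b}$, and we intersect with the known estimate.

Let $\mathfrak n^+\subset\mathfrak b\subset\mathfrak g$ be the positive nilpotent and Borel subalgebras. By (1) and (Q),
$$\Delta\Theta\in2(1\otimes\tilde\xi)+Y\otimes U(\mathfrak n^+)\subset Y\otimes Y^{\mathfrak b}.$$
Also $[U(\mathfrak n^+),x^-_{i,r}]\subset Y^{\mathfrak b}$. The second inclusion in (25) now follows by induction from $b_{i,0}=x_i^+-x_i^-$ and $2b_{i,r+1}=[\Theta,b_{i,r}]$.

By (5), $\Delta h_{i,r}$ commutes with $\Delta\Theta$. We show that every $W\in Y\otimes Y$ commuting with $\Delta\Theta$ lies in $Y\otimes Y^{\mathfrak b}$.

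Suppose not, and choose $W'\in W+Y\otimes Y^{\mathfrak b}$ of least filtration degree. By the PBW theorem, $\operatorname{gr}(Y\otimes Y^{\mathfrak b})=U(\mathfrak a)$ with $\mathfrak a=\mathfrak g[t]\oplus\mathfrak b[t]$. By minimality, the symbol of $W'$ is not in $U(\mathfrak a)$. But $[\Delta\Theta,W']\in Y\otimes Y^{\mathfrak b}$, so the derivation $\mathcal D=\operatorname{ad}(Ht,Ht)$ maps this symbol into $U(\mathfrak a)$.

Symmetrization commutes with $\mathcal D$ and maps $\operatorname{Sym}\mathfrak a$ onto $U(\mathfrak a)$. We therefore obtain a polynomial $p\in\operatorname{Sym}(\mathfrak g[t]\oplus\mathfrak g[t])$ with $p\notin\operatorname{Sym}\mathfrak a$ and $\mathcal Dp\in\operatorname{Sym}\mathfrak a$.

Some variable $q_{\alpha,r}=(0,x_\alpha^-t^r)$ occurs in $p$. Choose one with $r$ maximal. Then
$$\frac{\partial(\mathcal Dp)}{\partial q_{\alpha,r+1}}=-\operatorname{ht}(\alpha)\,\frac{\partial p}{\partial q_{\alpha,r}}\ne0.$$
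This contradicts $\mathcal Dp\in\operatorname{Sym}\mathfrak a$. ∎
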